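\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\renewcommand\P{\mathbb P}
\newcommand\E{\mathbb E}
\newcommand\R{\mathbb R}
\newcommand\I{\mathbf 1}
\newcommand\cM{\mathcal M}
\newcommand\Cov{\mathrm{Cov}}
\newcommand\Ent{\mathrm{Ent}}

\newtheorem*{maintheorem}{Theorem \ref*{thm:main}}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\centering
{\LARGE The Free Energy and Storage Capacity of\\[.1cm] Dense Associative Memories}\\[.5cm]
\parbox{.8\textwidth}{\textit{Abstract}: We solve the Hopfield model with $p$-spin interactions and $\alpha N^{p-1}$ Bernoulli patterns, for every $p\ge3$, every $\alpha>0$ and every temperature. The free energy, as a function of the overlaps with all the patterns, is given by a Parisi-type formula, and at most one pattern is retrieved in equilibrium. We deduce that the storage capacity is a sharp threshold, both in the sense of Newman and in the sense of Gardner. We give an exact formula for each threshold, and its asymptotics for large $p$.}

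}

\section{Introduction}
A dense associative memory, or $p$-spin Hopfield model, stores $M$ independent uniform \textit{patterns} $\xi^k\in\{\pm1\}^N$ in the \textit{Hamiltonian}
\begin{equation}\label{eqn:H}
H(x)=-N^{1-p/2}\sum_{k=1}^M\big(f_N(S_k)-\E[f_N(S_k)]\big),\qquad S_k=\frac{x\cdot\xi^k}{\sqrt N},
\end{equation}
on \textit{configurations} $x\in\{\pm1\}^N$. Here $p\ge3$, and $f_N$ is a monic polynomial of degree $p$ whose coefficients converge to those of a polynomial $f$. There are two standard choices. The \textit{power model} has $f_N(s)=s^p$ \citep{newman,krotov}. The \textit{multilinear model} omits the terms of $S_k^p$ that contain a repeated site \citep{gardner,bovier}. What remains is the polynomial $K_p(S_k)$ given by $K_0=1$, $K_1=s$ and $K_{j+1}=sK_j-j(1-\frac{j-1}N)K_{j-1}$, so $f$ is the $p$th Hermite polynomial.

The basic question is how many patterns such a network can hold. Recall without errors is possible for $M$ of order $N^{p-1}/\log N$ \citep{krotov,demircigil}. If a fraction of errors is tolerated, the relevant scale is
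\[M=\lfloor\alpha N^{p-1}\rfloor,\]
which we assume throughout. \citet{newman} proved that the patterns are surrounded by energy barriers when $\alpha$ is small, and gave lower bounds on the largest such $\alpha$. \citet{gardner} predicted a phase diagram and a capacity by the replica method; see also \citet{abbott} and \citet{albanese}. For even $p$, \citet{bovier} proved that there is a spin glass transition, and found the free energy at high temperature and in the limit $p\to\infty$. The free energy for $p=2$ has recently been determined \citep{ali,camilli}; see also \citet{barra}. For fixed $p\ge3$, to our knowledge, the low temperature free energy and the value of the capacity have remained open. We determine both.

The constant subtracted in (\ref{eqn:H}) does not depend on $x$, and the prefactor makes the energy of a pattern close to $-N$. In order to include zero temperature, we define the \textit{free energy} of a set $A$ of configurations by
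\[F(A)=\frac1{\beta N}\log\sum_{x\in A}e^{-\beta H(x)},\]
and by $F(A)=\max_{x\in A}(-H(x)/N)$ when $\beta=\infty$, with $F(\emptyset)=-\infty$.

Retrieval is measured by the vector $m(x)\in\R^M$ of \textit{overlaps} $m_k=x\cdot\xi^k/N$. For $K\subset\R^M$, write $F[K]=F(\{x:m(x)\in K\})$, and let $K^\eta=K+[-\eta,\eta]^M$. We will express $F[K]$ through the mixed spin glass $X$, which is the centred Gaussian field with
\[\E[X(x)X(y)]=N\nu\Big(\frac{x\cdot y}N\Big),\qquad\nu(q)=\Cov\big(f(Z),f(Z')\big).\]
Here $Z,Z'$ are standard Gaussian with correlation $q$. By the Hermite expansion of $f$, the function $\nu$ is a polynomial with nonnegative coefficients and $\nu(0)=0$. We put $\sigma^2=\nu(1)$. In the multilinear model, $\nu(q)=p!\,q^p$.

Given $0\le q_0\le\dots\le q_\ell=1$ and $0=\zeta_0<\zeta_1\le\dots\le\zeta_\ell\le1$, let $v_0=\beta^2\nu'(q_0)$ and $v_j=\beta^2(\nu'(q_j)-\nu'(q_{j-1}))$. Starting from $\Phi_{\ell+1}(y)=\log(2\cosh y)$, define
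\[\Phi_j(y)=\zeta_j^{-1}\log\E\big[\exp\big(\zeta_j\Phi_{j+1}(y+\sqrt{v_j}Z)\big)\big],\]
which is read as $\E[\Phi_1(y+\sqrt{v_0}Z)]$ for $j=0$. For $h,u\in\R^n$, and $\tau$ uniform on $\{\pm1\}^n$, set
\begin{align}
P(\beta,h)&=\inf_{\ell,q,\zeta}\bigg\{\E[\Phi_0(h\cdot\tau)]-\frac{\beta^2}2\sum_{j=1}^\ell\zeta_j\int_{q_{j-1}}^{q_j}q\nu''(q)\,dq\bigg\},\label{eqn:P}\\
\Psi(\beta,u)&=\inf_{h\in\R^n}\big\{P(\beta,h)-h\cdot u\big\},\qquad\Gamma(u)=\lim_{\beta\to\infty}\frac{\Psi(\beta,u)}\beta.\nonumber
\end{align}
Thus $P$ is the Parisi formula for $X$ in an external field. The functions $\Psi$ and $\Gamma$ are finite exactly on the set $\cM$ of vectors $u$, of any length, such that $h\cdot u\le\E|h\cdot\tau|$ for all $h$. The limiting landscape is
\[L(u)=\sum_ku_k^p+\frac1\beta\Psi(\beta\sqrt\alpha,u),\qquad\text{or}\qquad L(u)=\sum_ku_k^p+\sqrt\alpha\,\Gamma(u)\quad\text{if }\beta=\infty.\]
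A scalar argument $s$ always refers to the case $n=1$. An event holds \textit{with overwhelming probability} (w.o.p.) if its probability is at least $1-e^{-cN}$ for some $c>0$ and all large $N$.

\begin{theorem}\label{thm:main}
Let $\alpha>0$, $0<\beta\le\infty$ and $\epsilon,\eta>0$. Then w.o.p., every $K\subset\R^M$ satisfies
\[F[K]\le\sup_{K^\eta}L+\epsilon\qquad\text{and}\qquad F[K^\eta]\ge\sup_KL-\epsilon.\]
\end{theorem}

Theorem \ref{thm:main} covers mixtures of any number of patterns. We will show that mixtures are never optimal, so that the equilibrium problem is one-dimensional.

\begin{corollary}\label{cor:free}
Almost surely,
\[\lim_{N\to\infty}F\big(\{\pm1\}^N\big)=\max_{0\le s\le1}L(s).\]
Let $K_*$ consist of the vectors $\pm se_k\in\R^M$, where $s$ is a maximiser and $e_k$ is a coordinate vector. For every $\eta>0$, w.o.p.\ the configurations with $m(x)\notin K_*^\eta$ have exponentially small Gibbs measure, or include no ground state if $\beta=\infty$. Every nonzero maximiser satisfies $s^{p-2}\ge\sigma\sqrt\alpha/8$.
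\end{corollary}
\begin{proof}
Write $|u|$ for the Euclidean norm. By Theorem \ref{thm:shape}(a),
\[L(u)\le L(|u|)-|u|^2\big(|u|^{p-2}-\|u\|_\infty^{p-2}\big).\]
The limit follows from Theorem \ref{thm:main} with $K=\R^M$. Since $L$ is continuous on $[0,1]$, the same inequality shows that outside $K_*^{\eta/2}$ it stays below its maximum by a margin independent of $M$. Applying Theorem \ref{thm:main} to the complement of $K_*^\eta$ gives the second claim. The last follows from $L(s)\ge L(0)$ and Theorem \ref{thm:shape}(b).
\end{proof}

In particular, retrieval sets in discontinuously. For $\alpha>64/\sigma^2$, the free energy equals that of the spin glass $\sqrt\alpha X$ at every temperature, so the two models have the same critical temperature.

There are two classical notions of capacity on this scale. Newman's compares a pattern with the Hamming sphere around it, through the \textit{barrier}
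\[b_k(r)=\frac1N\min\big\{H(x)-H(\xi^k):x\text{ differs from }\xi^k\text{ at exactly }\lfloor rN\rfloor\text{ sites}\big\}.\]
Gardner's, which follows \citet{amit}, asks for a metastable state correlated with one pattern. To formulate it, for $0<a<1$ and $0<\delta\le1$ let
\[U_k=\{x:m_k\ge a,\ |m_j|\le\delta\text{ for all }j\ne k\}.\]
Let $\partial U_k$ be the set of configurations in $U_k$ that can leave it by one spin flip, and call $d_k(a,\delta)=F(U_k)-F(\partial U_k)$ the \textit{depth}. The two capacities turn out to be given by
\begin{equation}\label{eqn:capacities}
\sqrt{\alpha_1}=\sup_{0<s<1}\ \inf_{u\in\cM,\,u_1=s}\frac{1-\sum_ku_k^p}{\Gamma(u)},\qquad
\sqrt{\alpha_2}=\sup_{0<s<1}\frac{ps^{p-1}}{|\Gamma'(s)|}.
\end{equation}
The first ratio is $+\infty$ if $\Gamma(u)=0$, and the second supremum is over the points where the concave function $\Gamma$ is differentiable.

\begin{theorem}\label{thm:capacity}
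We have $0<\alpha_1<\alpha_2<\infty$, and the following hold.
\begin{enumerate}
\item[(a)] If $\alpha<\alpha_1$, there are $r\in(0,\frac12)$ and $c>0$ such that w.o.p.\ $b_k(r)\ge c$ for all $k$. If $\alpha>\alpha_1$, then for every $r\in(0,\frac12)$ there is $c>0$ such that w.o.p.\ $b_k(r)\le-c$ for all $k$.
\item[(b)] Let $0<\beta\le\infty$. If $L$ is nonincreasing on $[0,1]$, then for all $a,\delta$ and $c>0$, w.o.p.\ $d_k(a,\delta)\le c$ for all $k$. Otherwise there are $a,\delta$ and $c>0$ such that w.o.p.\ $d_k(a,\delta)\ge c$ for all $k$. At $\beta=\infty$, the second case occurs if and only if $\alpha<\alpha_2$.
\item[(c)] As $p\to\infty$, both $\alpha_1$ and $\alpha_2$ are asymptotic to $1/(2(p-1)!\log p)$ in the multilinear model, and to $1/(2(2p-3)!!\log p)$ in the power model.
\end{enumerate}
\end{theorem}

The replica calculations rest on the picture of \citet{amit}, in which a few patterns condense and the others act as Gaussian noise. Two things stand in the way of a proof. The configuration decides which patterns condense, and it could also gain energy from a large number of moderate overlaps. Moreover, $S_k^p$ has no exponential moments uniformly in $N$, and a single pattern can change the free energy at leading order, so the Hamiltonian as a whole cannot be replaced by a Gaussian one.

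Our approach comes from \citet{zhao}, who showed that the quadratic Hopfield model approaches the Sherrington-Kirkpatrick model as $M/N\to\infty$. His idea is to interpolate to the Gaussian model, and to control the error by removing one pattern and playing the Hoeffding tail of its overlap against its energy. This works when the energy is a small multiple of $S_k^2$. In our model,
\[N^{1-p/2}S_k^p=m_k^{p-2}S_k^2,\]
so every pattern with $|m_k|\le\delta$ is in Zhao's regime, whatever the values of $\alpha$ and $\beta$, once $\delta$ is small. Only boundedly many patterns are left over. Because all our estimates fail with exponentially small probability, we can afford a union bound over which patterns these are. They then act on a spin glass through a ferromagnetic interaction, a situation studied by \citet{chen14} and \citet{chenissa}.

We note that barriers and depths are measured across level sets of the overlaps. Positive ones imply that the dynamics retain the memory (Remark \ref{rem:dynamics}). Above the thresholds a particular dynamics might still be slowed by the glassy noise, and we make no claim about this.

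\section{Overlap Bounds}
This section splits the Hamiltonian into finitely many large overlaps and a sum of bounded terms. For a bounded function $\phi$, define the \textit{bulk}
\[B(x)=N^{1-p/2}\sum_{k=1}^M\big(\phi(S_k)-\E[\phi(S_k)]\big).\]
We will use the following form of Chernoff's bound. Let $Y_1,\dots,Y_M$ be independent copies of $Y$, and let $\lambda=4N^{1-p/2}/\epsilon$. Then
\begin{equation}\label{eqn:chernoff}
\E\big[Y^2e^{\lambda|Y|}\big]\le\frac{\epsilon^2}{8\alpha}
\quad\Longrightarrow\quad
\P\bigg[N^{1-p/2}\Big|\sum_k(Y_k-\E Y)\Big|>\epsilon N\bigg]\le2e^{-3N}.
\end{equation}
Indeed, $\log\E[e^{\pm\lambda(Y-\E Y)}]\le\E[e^{\pm\lambda Y}-1\mp\lambda Y]\le\frac12\lambda^2\E[Y^2e^{\lambda|Y|}]\le N/M$, so each tail has probability at most $e^{N-4N}$.

\begin{theorem}\label{thm:split}
For every $\epsilon>0$ there is a bounded Lipschitz function $\phi$ with $\E[(f-\phi)(Z)^2]\le\epsilon^2$ and the following property. If $\delta>0$ is small enough and $n=\lceil2/\delta^2\rceil$, then w.o.p., for every $x$:
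\begin{enumerate}
\item[(a)] fewer than $n$ indices $k$ have $|m_k|>\delta$;
\item[(b)] for every set $I$ of at most $2n$ indices that contains all of these,
\[\Big|H(x)+B(x)+N\sum_{k\in I}m_k^p\Big|\le2\epsilon N.\]
\end{enumerate}
\end{theorem}
\begin{proof}
By Hoeffding's inequality, w.o.p.\ $|\xi^j\cdot\xi^k|\le N/n$ for all $j\ne k$. The Gram matrix of any $n$ patterns then has norm at most $2N$, so their squared overlaps with any $x$ sum to at most $2\le n\delta^2$. This proves (a).

Let $\phi=\max(-R,\min(R,f))$, with $R$ to be chosen. Fix $x$, and let
\[Y_k=f_N(S_k)\I_{\{|m_k|\le\delta\}}-\phi(S_k).\]
Since $|f_N(s)|\le2|s|^p+C$, we have
\[\lambda|Y_1|\le\frac8\epsilon\delta^{p-2}S_1^2+o(1)\le\frac{S_1^2}8+o(1)\]
as soon as $\delta^{p-2}\le\epsilon/64$. The tail bound $\P[S_1^2>t]\le2e^{-t/2}$ gives $\E[e^{S_1^2/4}]\le3$. By Cauchy-Schwarz, $\E[Y_1^2e^{\lambda|Y_1|}]\le2\E[Y_1^4]^{1/2}$ for large $N$. The central limit theorem and uniform integrability give $\E[Y_1^4]\to\E[(f-\phi)(Z)^4]$, which tends to zero as $R\to\infty$. We can therefore choose $R$, independently of $\delta$, so that $\E[(f-\phi)(Z)^2]\le\epsilon^2$ and (\ref{eqn:chernoff}) applies for large $N$. By a union bound, w.o.p.\ the centred $Y_k$ contribute at most $\epsilon N$ in absolute value to $H(x)$, for all $2^N$ configurations.

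It remains to consider the terms $N^{1-p/2}f_N(S_k)\I_{\{|m_k|>\delta\}}$. Their means are exponentially small. Fewer than $n$ of them are nonzero, and each of those equals $Nm_k^p+O(\sqrt N)$. The other indices of $I$ change the sum in (b) by at most $2n\delta^pN\le6\delta^{p-2}N\le\epsilon N/2$.
\end{proof}

One consequence is that the energy is continuous in the Hamming distance.

\begin{corollary}\label{cor:cont}
For every $\epsilon>0$ there is $\eta>0$ such that w.o.p., $|H(x)-H(y)|\le6\epsilon N$ whenever $x$ and $y$ differ at no more than $\eta N$ sites.
\end{corollary}
\begin{proof}
Take $\phi,\delta,n$ from Theorem \ref{thm:split}. The variable $Y=\phi(S_1(x))-\phi(S_1(y))$ is bounded, and $\E[Y^2]\le4\eta\,\mathrm{Lip}(\phi)^2$. For small $\eta$, (\ref{eqn:chernoff}) and a union bound over at most $4^N$ pairs give $|B(x)-B(y)|\le\epsilon N$. Now apply Theorem \ref{thm:split}(b) to $x$ and $y$ with a common set $I$. The two sums over $I$ differ by at most $4np\eta$, which is at most $\epsilon$ for small $\eta$.
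\end{proof}

For lower bounds, we also need to know that the bulk creates no large overlaps of its own. This is the leave-one-out argument of \citet{zhao}, which is particularly short here because $\phi$ is bounded.

\begin{theorem}\label{thm:loo}
Fix $n$, $\delta>0$, $\beta<\infty$ and a bounded $\phi$. Let $A$ be a set of configurations determined by $\xi^1,\dots,\xi^n$, and let $A_0=\{x\in A:|m_k|\le\delta\text{ for all }k>n\}$. Then w.o.p.,
\[\sum_{x\in A_0}e^{\beta B(x)}\ge\frac12\sum_{x\in A}e^{\beta B(x)}.\]
\end{theorem}
\begin{proof}
Condition on the first $n$ patterns, and assume that $A\ne\emptyset$. Let $G$ be the probability measure on $A$ proportional to $e^{\beta B}$. For $k>n$, define $G^*$ in the same way with the $k$th term of $B$ deleted. That term is uniformly $o(1)$, so $G\le2G^*$ for large $N$. As $G^*$ is independent of $\xi^k$, Hoeffding's inequality gives $\E[G(|m_k|>\delta)]\le4e^{-\delta^2N/2}$. Sum over $k$ and use Markov's inequality.
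\end{proof}

\section{Main Result}
We use the Parisi formula in the following form \citep{guerra,talagrand,panchenko14}. Suppose that $\xi^1,\dots,\xi^n$ are deterministic, and that for each $\tau\in\{\pm1\}^n$ the proportion of sites $i$ with $(\xi^1_i,\dots,\xi^n_i)=\tau$ tends to $2^{-n}$. Then
\begin{equation}\label{eqn:parisi}
\lim_{N\to\infty}\frac1N\E\bigg[\log\sum_x\exp\Big(\beta X(x)+N\sum_{k\le n}h_km_k\Big)\bigg]=P(\beta,h).
\end{equation}
The external field takes finitely many values. It is covered by the multi-species form of the formula, with one species for each $\tau$, since $\nu$ is convex on $[0,\infty)$; see Theorem 1.1 of \citet{cim}.

We record some elementary consequences. Since $\E[\max X]\le N\sigma\sqrt{2\log2}$,
\[0\le P(\beta,h)-\E|h\cdot\tau|\le\log2+\beta\sigma\sqrt{2\log2}.\]
Hence $\Psi(\beta,\cdot)$ is nonnegative and bounded on $\cM$, and equals $-\infty$ elsewhere. Taking $h=u$ shows that $|u|\le1$ on $\cM$, and the scalars in $\cM$ form the interval $[-1,1]$. Comparing the sum in (\ref{eqn:parisi}) with its largest term, after replacing $h$ by $\beta h$, shows that $\Gamma$ exists and that
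\begin{equation}\label{eqn:zerotemp}
0\le\Psi(\beta,u)/\beta-\Gamma(u)\le(\log2)/\beta\qquad\text{on }\cM.
\end{equation}
Both $\Psi(\beta,\cdot)$ and $\Gamma$ are concave and upper semicontinuous, and therefore continuous on $[-1,1]$. They are invariant under permuting coordinates. Since $P$ is convex and even in each $h_k$, they also satisfy
\begin{equation}\label{eqn:delete}
\Psi\big(\beta,(u,u')\big)\le\Psi\big(\beta,(u,0)\big)=\Psi(\beta,u).
\end{equation}

We reach Theorem \ref{thm:main} through two simpler versions. The first concerns the Gaussian model. It is a form of a known large deviation principle \citep{chen14,chenissa}, and we include the short proof. Write $\E_X$ for the expectation over $X$, which is independent of the patterns.

\begin{maintheorem}[Gaussian Version]
Fix $n$, $\beta<\infty$, $\epsilon>0$ and $Q\subset\R^n$, and let $A=\{x:(m_1,\dots,m_n)\in Q\}$. Then w.o.p.,
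\[\frac1N\E_X\Big[\log\sum_{x\in A}e^{\beta X(x)}\Big]\quad
\begin{cases}\le\sup_Q\Psi(\beta,\cdot)+\epsilon&\text{if $Q$ is closed},\\ \ge\sup_Q\Psi(\beta,\cdot)-\epsilon&\text{if $Q$ is open}.\end{cases}\]
\end{maintheorem}
\begin{proof}
Let $\E'$ be the expectation tilted by $\exp(\zeta_j\Phi_{j+1}(y+\sqrt{v_j}Z))$. Then $\Phi_j'=\E'[\Phi_{j+1}']$ and $\Phi_j''=\E'[\Phi_{j+1}'']+\zeta_j\mathrm{Var}'(\Phi_{j+1}')$, so by induction $\Phi_j''+(\Phi_j')^2\le1$. It follows from (\ref{eqn:P}) that $P(\beta,h)-|h|^2/2$ is an infimum of concave functions of $h$. Since $P(\beta,\cdot)$ is also convex, it is differentiable.

Take deterministic patterns as in (\ref{eqn:parisi}). By Gaussian concentration, (\ref{eqn:parisi}) holds almost surely without the expectation, first for rational $h$, and then for all $h$ by Lipschitz continuity. The G\"artner-Ellis theorem shows that, under the measure proportional to $e^{\beta X}$, the vector $(m_1,\dots,m_n)$ satisfies a large deviation principle with rate $P(\beta,0)-\Psi(\beta,\cdot)$. Using concentration once more, we obtain the claimed inequalities for all large $N$. If $Q$ is closed and the supremum is $-\infty$, this means that $A$ is eventually empty, because the left side is nonnegative for nonempty $A$.

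The sequence of patterns was arbitrary. Hence there is $\rho>0$ such that the inequalities hold for all large $N$ and all patterns whose $2^n$ proportions are within $\rho$ of $2^{-n}$. Random patterns satisfy this condition w.o.p.
\end{proof}

Next we interpolate between the bulk and the Gaussian model. We exchange one pattern at a time, in the manner of \citet{chatterjee}; see also \citet{carmonahu}.

\begin{maintheorem}[Bounded Version]
Fix $n$, $\beta<\infty$ and $0<\epsilon<1$. Let $\phi$ be bounded and continuous with $\E[(f-\phi)(Z)^2]\le\epsilon^2$, and let $A$ be determined by $\xi^1,\dots,\xi^n$. Then w.o.p., either $A$ is empty or
\[\bigg|\log\sum_{x\in A}e^{\beta B(x)}-\E_X\Big[\log\sum_{x\in A}e^{\beta\sqrt\alpha X(x)}\Big]\bigg|\le C\epsilon N,\]
where $C$ depends only on $\alpha$, $\beta$ and $\sigma$.
\end{maintheorem}
\begin{proof}
Condition on the first $n$ patterns and drop their terms from $B$, at a cost of $o(1)$. All estimates below are uniform in $A$. Let $\lambda=\beta N^{1-p/2}$. Changing one pattern changes $\log\sum_Ae^{\beta B}$ by at most $2\lambda\|\phi\|_\infty$, and $M\lambda^2=O(N)$. By the bounded differences inequality, this logarithm is w.o.p.\ within $\epsilon N$ of its mean.

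Let $Y_k(x)=\phi(S_k)-\E[\phi(S_k)]$, and let $W_k$ be independent centred Gaussian fields with the same covariance as $Y_k$. Replace $Y_k$ by $W_k$ for $k=n+1,\dots,M$ in turn. The $k$th step changes the mean by
\[\E\big[\log\langle e^{\lambda W_k}\rangle\big]-\E\big[\log\langle e^{\lambda Y_k}\rangle\big],\]
where $\langle\cdot\rangle$ is the Gibbs average on $A$ formed from all the other terms. It is independent of $Y_k$ and $W_k$. For $V$ equal to either field, Taylor's theorem gives
\begin{equation}\label{eqn:taylor}
\E\big[\log\langle e^{\lambda V}\rangle\big]=\frac{\lambda^2}2\E\big[\langle V^2\rangle-\langle V\rangle^2\big]+O(\lambda^3).
\end{equation}
To justify the remainder, note that the third derivative of $\log\langle e^{tV}\rangle$ is bounded in absolute value by
\[8\frac{\langle|V|^3e^{tV}\rangle}{\langle e^{tV}\rangle}\le8\langle|V|^3e^{tV}\rangle\langle e^{-tV}\rangle.\]
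By Cauchy-Schwarz and independence, the mean of the right side is bounded for $0\le t\le1$ in terms of $\|\phi\|_\infty$. The main term of (\ref{eqn:taylor}) depends only on the covariance of $V$. The total cost of all the replacements is therefore $O(M\lambda^3)=O(N^{2-p/2})=o(N)$.

We are left with the Gaussian field $N^{1-p/2}\sum_{k>n}W_k$. By the two-dimensional central limit theorem, its covariance at $x,y$ is
\[N\big(\alpha\,\Cov(\phi(Z),\phi(Z'))+o(1)\big),\]
where $Z,Z'$ have correlation $x\cdot y/N$. The error is uniform in $x,y$, since the theorem applies along any sequence for which $x\cdot y/N$ converges. This covariance differs from that of $\sqrt\alpha X$ by at most $N(\alpha\epsilon(2\sigma+\epsilon)+o(1))$. Finally, along the interpolation of \citet{guerratoninelli} between two Gaussian fields whose covariances differ by $\Delta$, the mean log partition function has derivative $\frac12\beta^2\E\langle\Delta(x,x)-\Delta(x,y)\rangle$. This is at most $\beta^2\max|\Delta|$ in absolute value.
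\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Passing from a finite $\beta$ to $\beta=\infty$ changes $F$ by at most $(\log2)/\beta$, and by (\ref{eqn:zerotemp}) the same is true of $L$. So we may assume that $\beta<\infty$. It suffices to prove the inequalities for $\epsilon<1$ with $C\epsilon$ in place of $\epsilon$, where $C$ depends only on $\alpha,\beta,\sigma$.

Take $\phi,\delta,n$ from Theorem \ref{thm:split}, with $2\delta\le\eta$ and $\delta^{p-2}\le\epsilon$. Cover $[-1,1]^n$ by finitely many closed cubes $Q$, and let $Q'$ be the open cube with the same centre and twice the side. Choose them so small that each $Q'$ has side at most $\eta$, and $\sum_{k\le n}u_k^p$ varies by at most $\epsilon$ on it. For a set $I$ of $n$ indices, let
\[A(I,Q)=\{x:(m_k)_{k\in I}\in Q,\ |m_k|\le\delta\text{ for all }k\notin I\}.\]
We claim that w.o.p., for all $I$ and $Q$,
\begin{equation}\label{eqn:cells}
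F\big(A(I,Q)\big)\le\sup_QL+C\epsilon,\qquad F\big(A(I,Q')\big)\ge\sup_QL-C\epsilon.
\end{equation}
There are polynomially many pairs $(I,Q)$, so we may fix $Q$ and take $I=\{1,\dots,n\}$. On both sets, Theorem \ref{thm:split} replaces $-H$ by $B+N\sum_Im_k^p$, and the last term is constant up to $\epsilon N$. In the resulting sum of $e^{\beta B}$ we may drop the constraints on $k\notin I$. This is immediate for the upper bound, and is Theorem \ref{thm:loo} for the lower bound. The Bounded Version, followed by the Gaussian Version at inverse temperature $\beta\sqrt\alpha$, now gives (\ref{eqn:cells}).

By Theorem \ref{thm:split}(a), the sets $A(I,Q)$ cover all configurations. If one of them contains an $x$ with $m(x)\in K$, then every vector whose $I$-coordinates lie in $Q$ and whose other coordinates vanish belongs to $K^\eta$. Summing (\ref{eqn:cells}) over these polynomially many sets gives the upper bound on $F[K]$.

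For the lower bound, let $u\in K\cap\cM$. Since $|u|\le1$, some set $I$ of $n$ indices contains every $k$ with $|u_k|>\delta$. Choose $Q$ containing $(u_k)_{k\in I}$. By (\ref{eqn:delete}), $L(u)\le\sup_QL+\delta^{p-2}$. Every $x\in A(I,Q')$ has $\|m(x)-u\|_\infty\le\eta$, so (\ref{eqn:cells}) gives $F[K^\eta]\ge L(u)-C\epsilon$.
\end{proof}

The last result of this section contains the two properties of $\Psi$ used in Corollary \ref{cor:free}. The first extends the concavity of $\log\cosh\sqrt t$, which rules out mixtures when there are finitely many patterns. Related monotonicity properties of the Parisi recursion appear in \citet{panchenko05}.

\begin{theorem}\label{thm:shape}
Let $0<\beta<\infty$.
\begin{enumerate}
\item[(a)] For every vector $u$, we have $\Psi(\beta,u)\le\Psi(\beta,|u|)$.
\item[(b)] We have $-\partial_s\Psi(\beta,s)\ge\beta\sigma s/4$ wherever the derivative exists in $(0,1)$. Consequently, $\Psi(\beta,s)-\Psi(\beta,t)\ge\beta\sigma(t^2-s^2)/8$ for $0\le s\le t\le1$.
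\end{enumerate}
The same statements hold for $\Gamma$, with $\sigma$ in place of $\beta\sigma$.
\end{theorem}
\begin{proof}
(a) The function $\Phi_j$ is obtained from $\Phi_{j+1}$ by running the equation $\partial_t\Phi=\frac12(\Phi''+\zeta_j(\Phi')^2)$ for time $v_j$. The solution is even in $y$, and differentiating the recursion shows that each of its $y$-derivatives is bounded. The third derivative $w=\Phi'''$ solves
\[\partial_tw=\tfrac12w''+\zeta_j\Phi'w'+3\zeta_j\Phi''w,\qquad w(t,0)=0.\]
This is a linear equation with bounded coefficients, so the maximum principle preserves the inequality $w\le0$ on $y\ge0$. That inequality holds for $\log\cosh$, and hence for $\Phi_0$.

Thus $\Phi_0'$ is concave on $[0,\infty)$ and vanishes at $0$. It follows that $\Phi_0'(y)/y$ is nonincreasing, which says that $t\mapsto\Phi_0(\sqrt t)$ is concave. Since $\E[(h\cdot\tau)^2]=|h|^2$, Jensen's inequality gives $\E[\Phi_0(h\cdot\tau)]\le\Phi_0(|h|)$, and so $P(\beta,h)\le P(\beta,|h|)$. Restricting the infimum that defines $\Psi(\beta,u)$ to multiples of $u$ proves (a).

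(b) Let $\tilde P(\beta,b)$ be the limit of $N^{-1}\E[\log\sum_xe^{\beta X(x)+b\,g\cdot x}]$, where $g$ is an independent standard Gaussian vector. The law of $X$ is invariant under flipping coordinates, so we may replace each $g_i$ by $|g_i|$. Jensen's inequality then gives $P(\beta,h)\le\tilde P(\beta,h\sqrt{\pi/2})$ for scalar $h\ge0$.

For a mixed spin glass with covariance function $\sum_{j\ge1}\beta_j^2q^j$, the Parisi formula is differentiable in each $\beta_j$. The derivative is $\beta_j\int(1-q^j)\,d\mu$, where the Parisi measure $\mu$ is a probability measure on $[0,1]$ \citep[Theorem 3.7]{panchenko13}. For the covariance function $\beta^2\nu(q)+b^2q$, this gives
\[\partial_b\tilde P=b\int(1-q)\,d\mu,\qquad\partial_\beta\tilde P=\beta\int\big(\sigma^2-\nu(q)\big)\,d\mu.\]
Now $\nu(q)\le\sigma^2q$ on $[0,1]$, and the bound on $\E[\max X]$ gives $\partial_\beta\tilde P\le\sigma\sqrt{2\log2}$. Hence $\partial_b\tilde P\le b\sqrt{2\log2}/(\beta\sigma)$. Integrating, and using $\pi\sqrt{2\log2}<4$, we obtain
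\[P(\beta,h)\le P(\beta,0)+\frac{h^2}{\beta\sigma}.\]
Since $P(\beta,0)=\Psi(\beta,0)$, the choice $h=\beta\sigma s/2$ yields $\Psi(\beta,s)\le\Psi(\beta,0)-\beta\sigma s^2/4$. Letting $\beta\to\infty$ gives $\Gamma(s)\le\Gamma(0)-\sigma s^2/4$. In both cases, concavity turns this into the bound on the derivative.
\end{proof}

\section{Storage Capacity}
To evaluate the capacities we need the behaviour of $\Gamma$ close to a pattern. Let $D(r)=\nu(1)-\nu(1-4r)$ and $\Ent(r)=-r\log r-(1-r)\log(1-r)$.

\begin{theorem}\label{thm:edge}
We have $\Gamma(1)=0$. As $r\to0$, uniformly in $p$ and $f$,
\[\Gamma(1-2r)^2=(2+o(1))\,r\log(1/r)\,D(r).\]
\end{theorem}
\begin{proof}
Let $0\le r<r'<\frac14$, and let $A=\{x:|m_1-(1-2r)|<2(r'-r)\}$. By the Gaussian Version of Theorem \ref{thm:main}, (\ref{eqn:zerotemp}) and the continuity of $\Gamma$, the quantity $N^{-1}\E_X[\max_AX]$ tends to $\Gamma(1-2r)$ as $N\to\infty$ and then $r'\downarrow r$.

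Any $x,y\in A$ have $q=x\cdot y/N\ge1-4r'$. Since $\nu$ is convex and increasing on $[0,1]$,
\[\frac{D(r')}{4r'}(1-q)\le\nu(1)-\nu(q)\le D(r').\]
By the Sudakov-Fernique inequality, $\E_X[\max_AX]$ is therefore at least the expected maximum of the linear field $\sqrt{D(r')/4r'}\,g\cdot x$. It is at most that of $|A|$ independent centred Gaussians of variance $ND(r')$. The upper bound gives $\Gamma(1-2r)^2\le2\Ent(r)D(r)$, and in particular $\Gamma(1)=0$.

For the lower bound, flip $\xi^1$ at the $\lfloor rN\rfloor$ sites where $g_i\xi^1_i$ is smallest. This gives $\Gamma(1-2r)^2\ge D(r)\psi(r)^2/r$, where $\psi(r)=\E[Z\I_{\{Z>z\}}]$ and $\P[Z>z]=r$. Both $2\Ent(r)$ and $\psi(r)^2/r$ are asymptotic to $2r\log(1/r)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:capacity}(a)]
Take $\beta=\infty$. Let $E_n(s)$ be the supremum of $L(u)$ over $u\in\R^n$ with $u_1=s$, and let $E=\sup_nE_n$. Given $u\in\cM$, keep $u_1$ and the $n-1$ other coordinates of largest modulus. The remaining coordinates have modulus at most $n^{-1/2}$, so (\ref{eqn:delete}) gives $E\le E_n+n^{1-p/2}$. Each $E_n$ is upper semicontinuous by compactness, and hence so is $E$.

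Fix $0\le r<\frac12$ and $\epsilon>0$, and put $s=1-2r$. We claim that w.o.p., for every $k$, the maximum of $-H/N$ on the Hamming sphere of radius $\lfloor rN\rfloor$ around $\xi^k$ is within $\epsilon$ of $E(s)$. The upper bound follows from Theorem \ref{thm:main} and upper semicontinuity. For the lower bound, Theorem \ref{thm:main} provides an $x$ with $|m_k-s|\le\eta$ and $-H(x)/N\ge E(s)-\epsilon/2$. At most $\eta N$ flips move it onto the sphere, and Corollary \ref{cor:cont} bounds the cost when $\eta$ is small.

Since $E(1)=1+\sqrt\alpha\,\Gamma(1)=1$, the case $r=0$ gives the energy of the patterns themselves. Therefore, w.o.p.,
\[\max_k\big|b_k(r)-(1-E(s))\big|\le2\epsilon.\]
Now let $0<s<1$, and write $\rho(s)$ for the infimum in (\ref{eqn:capacities}). For $u\in\cM$ with $u_1=s$,
\[1-\sum_ku_k^p\ge c(s):=1-s^p-(1-s^2)^{p/2}>0.\]
If $\sqrt\alpha<\rho(s)$, it follows that $1-E(s)\ge(1-\sqrt\alpha/\rho(s))\,c(s)>0$. If $\sqrt\alpha>\rho(s)$, some such $u$ has $L(u)>1$, so $1-E(s)<0$. This proves (a).

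We also verify the inequalities between the thresholds. By (\ref{eqn:delete}) and Theorem \ref{thm:shape}(b),
\begin{equation}\label{eqn:order}
0<\sup_s\frac{c(s)}{\Gamma(s)}\le\sqrt{\alpha_1}\le\sup_s\frac{1-s^p}{\Gamma(s)},\qquad\sqrt{\alpha_2}\le\frac{4p}\sigma.
\end{equation}
Since $D(r)\ge4r\sigma^2$, Theorem \ref{thm:edge} shows that $\Gamma(s)/(1-s)\to\infty$ as $s\to1$, and by concavity $|\Gamma'(s)|\to\infty$ as well. So $(1-s^p)/\Gamma(s)$ attains its maximum at some $s_0\in[0,1)$. Integrate the inequality $ps^{p-1}\le\sqrt{\alpha_2}\,|\Gamma'(s)|$ over $[s_0,1]$. It is strict near $1$, so $\alpha_1<\alpha_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:capacity}(b)]
By a union bound, we may take $k=1$. Suppose first that $L$ is nonincreasing on $[0,1]$, and let $\eta$ be small. Since $L(u)\le L(|u|)$, Theorem \ref{thm:main} gives w.o.p.
\[F(U_1)\le L(a-\eta)+\epsilon,\qquad F\big[\{ae_1\}^\eta\big]\ge L(a)-\epsilon.\]
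Take any configuration counted in the second inequality, and flip at most $\eta N$ spins so that $m_1$ has its smallest possible value in $[a,1]$. The other overlaps then have modulus at most $3\eta\le\delta$, so the result lies in $\partial U_1$. This map is at most $e^{N\Ent(\eta)}$-to-one. By Corollary \ref{cor:cont},
\[F(\partial U_1)\ge L(a)-7\epsilon-\Ent(\eta)/\beta.\]
Taking $\epsilon$ and then $\eta$ small makes the depth at most $c$.

If $L$ is not nonincreasing, then by continuity there is $a\in(0,1)$ with $L^*:=\max_{[a,1]}L>L(a)$. Let $\kappa=\sigma\sqrt\alpha/8$, and choose $\delta\le1$ with $(2\delta)^{p-2}\le\kappa/2$. If $u\in\cM$ has $u_1\ge0$ and $|u_j|\le2\delta$ for all $j\ge2$, the two parts of Theorem \ref{thm:shape} give
\begin{equation}\label{eqn:transverse}
L(u)\le L(u_1)+\big((2\delta)^{p-2}-\kappa\big)\sum_{j\ge2}u_j^2\le L(u_1)-\frac\kappa2\sum_{j\ge2}u_j^2.
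\end{equation}
Let $\eta$ be small and $N$ large, and suppose that $\|u-m(x)\|_\infty\le\eta$ for some $x\in\partial U_1$. Then $u_1\ge a-\eta$, and either $|u_1-a|\le2\eta$ or $|u_j|\ge\delta/2$ for some $j\ge2$. By (\ref{eqn:transverse}), the continuity of $L$ and Theorem \ref{thm:main}, w.o.p.
\[F(\partial U_1)\le\max\big(L(a),\,L^*-\kappa\delta^2/8\big)+\epsilon.\]
The maximum $L^*$ is attained at a point $s>a$, and Theorem \ref{thm:main} with $K=\{se_1\}$ gives $F(U_1)\ge L^*-\epsilon$. For small $\epsilon$, the depth is thus bounded away from zero.

At $\beta=\infty$, the function $L$ is absolutely continuous on $[0,1]$, with derivative $ps^{p-1}-\sqrt\alpha\,|\Gamma'(s)|$. So it is nonincreasing exactly when $\alpha\ge\alpha_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:capacity}(c)]
We first check that $\nu(1-t/p)/\sigma^2\to e^{-\theta t}$, with $\theta=1$ in the multilinear model and $\theta=\frac12$ in the power model. The first case is immediate, and there $\sigma^2=p!$. In the second, the coefficient of $q^j$ in $\E[Z^pZ'^p]$ is $c_j=(p!)^2/(j!\,4^i(i!)^2)$ for $p=j+2i$. The ratio $c_{j-2}/c_j=j(j-1)/(p-j+2)^2$ shows that these weights concentrate on $j=p/2+o(p)$. This gives the limit, and also $\sigma^2\sim(2p-1)!!$.

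Let $\omega=\sigma\sqrt{2\log p/p}$. In both models, the claim is that $\omega\sqrt{\alpha_1}$ and $\omega\sqrt{\alpha_2}$ tend to $\theta^{-1/2}$. By Theorem \ref{thm:edge}, the concave increasing functions $\gamma_p(t)=\Gamma(1-2t/p)/\omega$ converge pointwise to
\[\gamma(t)=\sqrt{t(1-e^{-4\theta t})}.\]
Taking $s=1-2t/p$ in (\ref{eqn:order}) gives $\liminf\omega\sqrt{\alpha_1}\ge(1-e^{-2t})/\gamma(t)$, and the right side tends to $\theta^{-1/2}$ as $t\to0$.

Since $\alpha_1<\alpha_2$, it remains to bound
\[\omega\sqrt{\alpha_2}=\sup_{0<t<p/2}R_p(t),\qquad R_p(t)=\frac{2(1-2t/p)^{p-1}}{\gamma_p'(t)}.\]
By the arithmetic-geometric mean inequality,
\[\gamma'(t)=\frac{(1-e^{-4\theta t})+4\theta te^{-4\theta t}}{2\gamma(t)}\ge2\sqrt\theta\,e^{-2\theta t}\ge2\sqrt\theta\,e^{-2t}.\]
By concavity, the one-sided derivatives of $\gamma_p$ converge to $\gamma'$ uniformly on any interval $[t_0,T]\subset(0,\infty)$, and they are nonincreasing. Hence $\limsup_p\sup_{t\le T}R_p(t)\le\theta^{-1/2}e^{2t_0}$, where $t_0>0$ is arbitrary.

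For larger $t$, we use $(1-2t/p)^{p-2}\le e^{-t}$, which holds for $p\ge4$. Theorem \ref{thm:edge} gives $\gamma_p(t)^2=(1+o(1))\,tD(t/p)/\sigma^2$ uniformly on $[1,4\log p]$. As $D$ is increasing there, $\gamma_p(4t)\ge(2-o(1))\gamma_p(t)$ for $1\le t\le\log p$. On this range and for large $p$,
\[\gamma_p'(t)\ge\frac{\gamma_p(4t)-\gamma_p(t)}{3t}\ge\frac{\gamma(1)}{4t},\qquad R_p(t)\le\frac{8te^{-t}}{\gamma(1)}.\]
The last bound is less than $1$ for $t\ge T$ if $T$ is large. Finally, for $t\ge\log p$, Theorem \ref{thm:shape}(b) gives $R_p(t)\le4\sqrt{2p\log p}\,e^{-t}=o(1)$.
\end{proof}

\begin{remark}\label{rem:dynamics}
For $\alpha<\alpha_1$, no sequence of single flips that starts at a pattern and never raises the energy can reach distance $\lfloor rN\rfloor$ from it. If $\beta<\infty$ and $d_k(a,\delta)\ge c$, consider Glauber dynamics started from the Gibbs measure conditioned on $U_k$. At each step it lies in $\partial U_k$ with probability at most $e^{-\beta cN}$, so it stays in $U_k$ for an exponentially long time.
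\end{remark}

\end{document}
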